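\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Kb}{\overline K}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

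\title{Abelian points of birational maps of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which birational maps of a surface, with dynamical degree larger than $1$, have a Zariski dense set of periodic points defined over the maximal abelian extension of some number field. They are the quotients of monomial maps and of automorphisms of abelian surfaces with complex multiplication. For every other map, only finitely many periodic points outside the periodic curves have bounded degree over $\Kab$. The same holds for points whose orbit has bounded height for a long enough time. In particular $\Kab$ has the strong Bogomolov property for the canonical height of every H\'enon map.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to establish, for invertible dynamical systems in dimension two, the counterpart of the following recent theorem of Ferraguti and Pagano \cite{FP}. Throughout, $K$ is a number field and $\Kab$ is its maximal abelian extension.

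\begin{theorem}[Ferraguti--Pagano]\label{thm:FP}
Let $f\in K(x)$ have degree at least $2$, and suppose that $f$ is not conjugate to a power map, a signed Chebyshev map or a CM Latt\`es map. Then there is $\varepsilon>0$ such that only finitely many points of $\P^1(\Kab)$ have canonical height less than $\varepsilon$.
\end{theorem}

Let $X\subseteq\P^r$ be a smooth, geometrically irreducible projective surface over $K$, with hyperplane class $L$ and Weil height $h$. Let $f$ be a birational self-map of $X$ defined over $K$. We assume that $f$ is \emph{loxodromic}, meaning that its dynamical degree
$$\lambda=\lambda(f)=\lim_{n\to\infty}\big((f^n)^*L\cdot L\big)^{1/n}$$
is larger than $1$. Examples are H\'enon maps, automorphisms of positive entropy, and general Cremona transformations of degree at least $2$. Such a map has only finitely many periodic curves (Lemma \ref{lem:curves}).

\begin{definition}
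The map $f$ is \emph{special} if, over $\Kb$, there are an algebraic group $A$, an automorphism $\varphi$ of $A$, an integer $m\ge1$ and a dominant rational map $\pi\colon A\dashrightarrow X$ such that $\pi\circ\varphi=f^m\circ\pi$, where $A$ is either $\G_m^2$ or an abelian surface with complex multiplication.
\end{definition}

Here complex multiplication means that $\End(A)\otimes\Q$ contains a commutative semisimple algebra of dimension $4$.

We measure smallness directly on orbits. Put $I=\Ind(f)\cup\Ind(f^{-1})$. For $T>0$ and integers $\delta\ge1$, $N\ge0$, let $S_N(T,\delta)$ be the set of $x\in X(\Kb)$ such that:
\begin{itemize}
\item the points $x_j=f^j(x)$ with $|j|\le N$ are successively defined, lie outside $I$, and satisfy $h(x_j)\le T$;
\item $[\Kab(x):\Kab]\le\delta$.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f$ be a loxodromic birational map of a surface $X$ over $K$.
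\begin{enumerate}
\item Suppose that $f$ is not special. For every $T$ and $\delta$ there is $N$ such that $S_N(T,\delta)$ lies in the union of the periodic curves and a finite set of periodic points. Moreover, for every $\delta$, only finitely many periodic points outside the periodic curves have degree at most $\delta$ over $\Kab$.
\item Suppose that $f$ is special. Then there is a finite extension $K'/K$ such that the periodic points in $X(K'^{\,\mathrm{ab}})$ are Zariski dense.
\end{enumerate}
\end{theorem}

For the canonical heights $\hat h$ of Kawaguchi \cite{Kaw06,Kaw08} this gives the exact analogue of Theorem \ref{thm:FP}, in any bounded degree over $\Kab$.

\begin{corollary}\label{cor:heights}
Let $\delta\ge1$.
\begin{enumerate}
\item Let $f$ be a loxodromic polynomial automorphism of $\mathbb A^2$ over $K$. There is $\varepsilon>0$ such that the points $x\in\mathbb A^2(\Kb)$ with $[\Kab(x):\Kab]\le\delta$ and $\hat h(x)<\varepsilon$ are finite in number, and all of them are periodic.
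\item The same holds for a loxodromic automorphism of a projective surface that is not special, for the points outside its periodic curves.
\end{enumerate}
\end{corollary}

Let us outline the proof of Theorem \ref{thm:main}. If the sets $S_N(T,\delta)$ are all Zariski dense, we reach the conclusion in four steps:
$$\text{Abelian}\implies\text{Congruence}\implies\text{Periodic correspondence}\implies$$
$$\implies\text{Quotient of a group}\implies\text{Special}.$$

The first step attaches to a point $x$ and a prime $\p$ a Galois conjugate $x'$ that is congruent to $x$, or to its Frobenius twist, at a fixed proportion of the places above $\p$. For points of $\Kab$ these are the congruences of Amoroso--Dvornicich and Amoroso--Zannier \cite{AD,AZ}.

In the second step we show that many of the pairs $(x,x')$ lie on a periodic surface in $X\times X$. Passing from abelian small points to a periodic correspondence is the strategy of \cite{FP}, where it is carried out by equidistribution. A birational map raises a new difficulty. Its dynamical degree may drop modulo every prime \cite{Xie}, so there need be no place of good reduction for all the iterates at once. We work instead with an auxiliary polynomial. At a prime $\p$ above $p$ it gains a multiple of $(\log p)/p$, and it loses a multiple of the $\p$-adic proximity of the orbit to $I$. The losses have a finite sum over all primes, while the gains do not, so some prime works. Summing local gains of this size goes back to Bombieri--Zannier \cite{BZ}.

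The third step is geometric. A periodic correspondence gives either a symmetry of $f$ or a finite cover to which an iterate of $f$ lifts. We prove that if there are infinitely many such covers, then $f$ comes from a torus or an abelian surface. The main input is Serre's theorem that the plane Cremona group has the Jordan property \cite{Serre}.

In the fourth step we show that the correspondences lift Frobenius to an endomorphism of the abelian surface. This forces complex multiplication.

We close with earlier work. Dvornicich and Zannier \cite{DZ} classified the one-variable polynomials with infinitely many preperiodic points over the cyclotomic closure of $K$. Ji, Xie and Zhang \cite{JXZ} extended this to cyclotomic integral points of affine dynamical systems, and they showed that the cyclotomic periodic points of an automorphism of H\'enon type are not Zariski dense. These results rest on Loxton's theorem on cyclotomic integers, which does not apply to $\Kab$ or to non-integral points. Over $\Kab$, the conjecture of Andrews--Petsche \cite{AP} on backward orbits was settled in \cite{FP} and by Ji, Song and Xie \cite{JSX}. Torsion points and small points of abelian varieties over $\Kab$ were treated by Zarhin \cite{Zarhin} and by Baker and Silverman \cite{BS}. As far as we know, Theorem \ref{thm:main} is new already for H\'enon maps and for automorphisms of K3 surfaces, with $\delta=1$. Our proof is not effective.

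\subsection{Layout of the paper}
Section \ref{sec:heights} collects consequences of degree growth. Sections \ref{sec:cong} and \ref{sec:corr} contain the steps
$$\text{Abelian}\implies\text{Congruence}\implies\text{Periodic correspondence}.$$
Section \ref{sec:covers} contains the classification of covers needed for the third step. In Section \ref{sec:proof} we carry out the last two steps and prove Theorem \ref{thm:main}(1). In Section \ref{sec:special} we prove Theorem \ref{thm:main}(2) and Corollary \ref{cor:heights}.

\section{Periodic implies bounded height}\label{sec:heights}

Curves are irreducible and taken over $\Kb$. We write $f^m(C)$ for the strict transform of a curve $C$, and we put $\deg f^m(C)=0$ if $f^m$ contracts $C$. The curve is \emph{periodic} if $f^m(C)=C$ for some $m\ge1$. If $x$ and $f(x)$ lie outside $I$, then $f$ is a local isomorphism at $x$, and $K(f(x))=K(x)$.

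A \emph{cover} of $f$ is a birational self-map $g$ of a smooth projective surface $Y$ over $\Kb$, together with a dominant rational map $\pi\colon Y\dashrightarrow X$ such that $\pi\circ g=f^m\circ\pi$ for some $m\ge1$. Its degree is that of $\pi$. Since $\pi^*L$ is big, $\lambda(g)=\lambda^m$. We use three standard facts.
\begin{itemize}
\item[(F1)] There is $C\ge 1$ with $C^{-1}\lambda^n\le (f^{\pm n})^*L\cdot L\le C\lambda^n$ for all $n\ge0$. After finitely many blow-ups, the $n$-th powers of the operators $f^*$ and $(f^{-1})^*$ on $\NS(X)\otimes\R$ have norm $O(\lambda^n)$ \cite[Theorems 0.1 and 5.1]{DF}. We call such a model \emph{stable}.
\item[(F2)] A surface carrying a loxodromic map is rational, or birational to an abelian, K3 or Enriques surface \cite{Can99,DF}.
\item[(F3)] The dynamical degree of a loxodromic map is at least Lehmer's number $1.176\ldots$ \cite{BC}.
\end{itemize}

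The use of Siu's inequality in the next lemma is familiar; compare \cite{MW}. We measure degrees in products of projective spaces by the Segre embedding.

\begin{lemma}\label{lem:expansion}
There is $c_0>0$ such that the following hold for every $n\ge0$.
\begin{enumerate}
\item All but finitely many curves $C$ satisfy $\deg f^n(C)+\deg f^{-n}(C)\ge c_0\lambda^n\deg C$.
\item Outside a proper closed subset, $h(f^n(x))+h(f^{-n}(x))\ge c_0\lambda^nh(x)-O(1)$.
\item Let $Z\subseteq X\times X$ be irreducible of dimension $e$ and dominate both factors. Let $Z_n\subseteq(\P^r)^4$ be the closure of its image under
$$(x,y)\longmapsto\big(f^n(x),f^{-n}(x),f^n(y),f^{-n}(y)\big).$$
Then $\dim Z_n=e$ and $\deg Z_n\ge(c_0\lambda^n)^e\deg Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a blow-up of $X$ on which $f^n$ and $f^{-n}$ are morphisms. Let $L_0,L_n,L_{-n}$ be the three pullbacks of $L$, which are nef. By (F1),
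$$(L_n+L_{-n})^2\ge2L_n\cdot L_{-n}\ge2C^{-1}\lambda^{2n},\qquad (L_n+L_{-n})\cdot L_0\le2C\lambda^n.$$
By Siu's inequality \cite[Theorem 2.2.15]{Laz}, the class $L_n+L_{-n}-c_0\lambda^nL_0$ is big for any fixed $c_0<1/(2C^2)$. This gives (1) and (2).

For (3), pull this class back to a resolution of $Z$ by the two dominant projections, and add the results. We obtain a pseudo-effective class $M-c_0\lambda^nH$, with $M$ and $H$ nef and $H^e=\deg Z$. Hence $M^e\ge(c_0\lambda^n)^eH^e$. The map $Z\dashrightarrow Z_n$ is birational, so $M^e=\deg Z_n$.
\end{proof}

\begin{lemma}\label{lem:curves}
Only finitely many curves $C$ satisfy $\sup_{m\in\Z}\deg f^m(C)<\infty$. In particular $f$ has finitely many periodic curves, and no iterate of $f$ preserves a rational fibration over a curve.
\end{lemma}

\begin{proof}
Fix $n$ with $c_0\lambda^n>2$. In an orbit of bounded degree, a curve of maximal degree violates Lemma \ref{lem:expansion}(1). So there are finitely many such orbits. If the degrees in one of them are at most $b$, then every curve in it violates Lemma \ref{lem:expansion}(1) for any $n$ with $c_0\lambda^n>2b$. So each such orbit contains finitely many curves. Finally, the components of the fibres of an invariant fibration would have orbits of bounded degree.
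\end{proof}

\begin{lemma}\label{lem:groups}
Let $A$ be $\G_m^2$ or an abelian surface, and let $\varphi$ be a loxodromic automorphism of the variety $A$. Then $A$ contains no periodic curve, so every infinite $\varphi$-invariant subset of $A$ is Zariski dense. Moreover $\varphi$ is conjugate by a translation to a group automorphism, whose periodic points are exactly the torsion points.
\end{lemma}

\begin{proof}
The map $\varphi$ is a group automorphism $\varphi_0$ followed by a translation. The infinitely many translates of a periodic curve would all have orbits of bounded degree, contrary to Lemma \ref{lem:curves}. The map $\varphi_0$ is loxodromic too, so $\varphi_0^m-1$ has finite kernel and is an isogeny for every $m\ge1$. The last assertion follows.
\end{proof}

\begin{lemma}\label{lem:bounded}
The periodic points of $f$ outside the periodic curves have bounded height.
\end{lemma}

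\begin{proof}
We discard the finitely many cycles that meet $I$. Any other cycle has either all or none of its points on periodic curves. Take a cycle of the second kind, and let $x$ be a point of maximal height in it. By Lemma \ref{lem:expansion}(2) with $c_0\lambda^n\ge3$, either $h(x)$ is bounded or $x$ lies on one of finitely many fixed curves $C$.

In the latter case $C$ is not periodic, and no $f^m$ contracts it, since $f^m$ is a local isomorphism at $x$. So the curves $f^m(C)$ are distinct. By Lemma \ref{lem:curves} there is $m\in\Z$ with $\deg f^m(C)\ge3\deg C$. Comparing heights on $C$ gives $h(x)\ge h(f^m(x))\ge2h(x)-O(1)$.
\end{proof}

We say that $f$ has \emph{dense abelian orbits} if, for some number field of definition $K$ and some $T$ and $\delta$, the set $S_N(T,\delta)$ is Zariski dense for every $N$. The field $K$ can always be enlarged, because $\Kab\subseteq K'^{\,\mathrm{ab}}$ whenever $K\subseteq K'$.

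\begin{lemma}\label{lem:lift}
If $f$ has dense abelian orbits, then so does every cover of $f$.
\end{lemma}

\begin{proof}
Let $\pi\circ g=f^m\circ\pi$, with everything defined over $K$. Since $\pi^*L$ is big, an ample height on $Y$ is at most $C'(h\circ\pi+1)$ outside a proper closed subset. Suppose that $\pi(y)\in S_{mN}(T,\delta)$, and that $y$ avoids a suitable proper closed subset depending on $N$. Then $y$ lies in the set $S_N(C'(T+1),\delta\deg\pi)$ of $g$. These points $y$ are Zariski dense.
\end{proof}

\section{Abelian implies congruence}\label{sec:cong}

Absolute values extend the usual ones on $\Q$. A place $w$ of a number field $F$ has weight $n_w=[F_w:\Q_w]/[F:\Q]$. We put $d=[K:\Q]$. A prime $\p$ of $K$ above $p$ is called \emph{split} if $p$ is odd and $K_\p=\Q_p$. The places above a split prime have total weight $1/d$, and the sum of $(\log p)/p$ over the split primes diverges.

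\begin{lemma}\label{lem:cong}
Let $\p$ be split, let $F/K$ be finite, put $E=F\cap\Kab$, and suppose that $[F:E]\le\delta$. Put $q=p$ if $\p$ is unramified in $E$, and $q=1$ otherwise. There is $\tau\in\gal(\Kb/K)$ with the following properties.
\begin{enumerate}
\item There is a set of places $w\mid\p$ of the Galois closure of $F/K$, of total weight at least $1/(\delta d)$, for which
$$|\tau\gamma-\gamma^q|_w\le p^{-q/(\delta p)}\qquad\text{for all }\gamma\in F\text{ with }|\gamma|_w\le1.$$
\item If $q=1$, then $\tau$ is nontrivial on $E$, and $\tau^{p(p-1)\delta!}$ is trivial on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find $\sigma\in\gal(E/K)$, in the decomposition group of $\p$, such that
\begin{equation}\label{eq:sigma}
|\sigma a-a^q|_w\le p^{-q/p}\qquad\text{for all }w\mid\p\text{ and all }a\in\O_{E_w}.
\end{equation}
If $q=p$, take the Frobenius element.

If $q=1$, fix a place $w\mid\p$. By the local Kronecker--Weber theorem, $E_w\subseteq\Q_p^{\mathrm{nr}}(\zeta_{p^m})$ for some minimal $m\ge1$. The Galois group of $\Q_p^{\mathrm{nr}}(\zeta_{p^m})$ over $\Q_p^{\mathrm{nr}}(\zeta_{p^{m-1}})$ has order $p$ or $p-1$. One of its elements restricts to some $\sigma\ne1$ on $E$. This element multiplies $\zeta_{p^m}$ by a $p$-th root of unity, so it moves every integer by a multiple of $\zeta_p-1$. This gives \eqref{eq:sigma} at $w$, and then at every place above $\p$ because $E/K$ is abelian.

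Now let $w\mid\p$ be a place of the Galois closure. Write $\O_{F_w}=\O_{E_w}[\theta]$, and let $P$ be the minimal polynomial of $\theta$ over $E_w$. It has degree at most $\delta$. By \eqref{eq:sigma} we have $|P^\sigma(\theta^q)|_w\le p^{-q/p}$. So $P^\sigma$ has a root $\theta'$ with $|\theta'-\theta^q|_w\le p^{-q/(\delta p)}$. The embedding of $F_w$ that extends $\sigma$ and sends $\theta$ to $\theta'$ satisfies the inequality in (1).

There are at most $\delta$ embeddings of $F$ that extend $\sigma$. One of them therefore occurs for a set of places of weight at least $1/(\delta d)$, and we let $\tau$ extend it. If $q=1$, then $\tau^{p(p-1)}$ fixes $E$ and permutes the at most $\delta$ embeddings of $F$ over $E$. This gives (2).
\end{proof}

Given $\p$ and $\delta$, we fix one such $\tau$ for each field $F$. If $[\Kab(x):\Kab]\le\delta$, the lemma applies to $F=K(x)$. We then put $x'=\tau x$, and call $(x,x')$ a \emph{pair of type $q$}. If $x$ and $f(x)$ lie outside $I$, they generate the same field, so
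\begin{equation}\label{eq:equivariance}
f(x)'=f(x').
\end{equation}
Put $c=q/(\delta p)$ and $G_{ij}=X_i^qY_j-X_j^qY_i$, where $X_i$ and $Y_i$ are the coordinates on the two factors of $\P^r\times\P^r$. At the places of Lemma \ref{lem:cong}(1), coordinates of maximum norm $1$ satisfy
\begin{equation}\label{eq:close}
|G_{ij}(x,x')|_w\le p^{-c}\qquad\text{for all }i,j.
\end{equation}

\section{Congruence implies periodic correspondence}\label{sec:corr}

\subsection{An integral model}
In this section $X$ is stable. Resolve $f$ by a sequence of blow-ups $\alpha\colon W\to X$ above $\Ind(f)$, so that $\beta=f\circ\alpha$ is a morphism. Do the same for $f^{-1}$. Enlarge $K$ so that all the centres are rational, and so that $\NS(X_{\Kb})$ is generated by line bundles defined over $K$. Choose a finite set $S$ of primes such that the closure $\mathcal X$ of $X$ in $\P^r$ over $\O_{K,S}$ is smooth, and such that both resolutions extend over $\O_{K,S}$ as sequences of blow-ups along sections. Put $\mathcal L=\O_{\mathcal X}(1)$.

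For a finite place $w$ and a point $x\notin I$, put
$$\partial_w(x)=-\sum_{a\in I}\log\dist_w(x,a)\ \ge0,\qquad\partial_\p(x)=\sum_{w\mid\p}n_w\,\partial_w(x),$$
where $\dist_w(x,a)=\max_{i,j}|X_i(x)X_j(a)-X_j(x)X_i(a)|_w$ in coordinates of maximum norm $1$. The function $\partial_\p$ is invariant under $\gal(\Kb/K)$. The product formula, applied to a nonzero minor, gives
\begin{equation}\label{eq:sumprox}
\sum_\p\partial_\p(x)\le\sum_{a\in I}\big(h(x)+h(a)+\log2\big).
\end{equation}

Let $B$ be a line bundle on $\mathcal X$. Its pullback by $f$ is defined outside a subset of codimension $2$, so it extends uniquely to a line bundle $f^*B$ on $\mathcal X$. Each global section $s$ of $B$ gives a global section $f^*s$. We have $\beta^*B=\alpha^*f^*B\otimes\O(-E_B)$, where $E_B$ is a combination of the exceptional divisors whose coefficients depend linearly on the class of $B$ in $\NS(X)\otimes\R$. Each exceptional divisor lies in the scheme-theoretic preimage of the closure of a point of $I$. Hence the model norms at a place $w$ outside $S$ satisfy
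$$\|f^*s\|_w(x)\ \ge\ \|s\|_w(f(x))\cdot\exp\big(-C'\|B\|\,\partial_w(x)\big)\qquad(x\notin I),$$
where $\|B\|$ is the norm of the class of $B$, and $C'$ depends only on $X$ and $f$. The same holds for $f^{-1}$.

For $n\ge0$, pull back $\mathcal L$ and its coordinate sections $n$ times by $f^{\pm1}$. We obtain line bundles $\mathcal L_{\pm n}$ with sections $X_0^{(\pm n)},\dots,X_r^{(\pm n)}$. At a point $x\in S_n(T,\delta)$ these sections give homogeneous coordinates of $x_{\pm n}$. By (F1) we have $\|\mathcal L_{\pm n}\|=O(\lambda^n)$. Iterating the last inequality therefore gives a constant $C_1>0$ such that
\begin{equation}\label{eq:loss}
\log\max_i\|X_i^{(n)}\|_w(x)+\log\max_i\|X_i^{(-n)}\|_w(x)\ \ge\ -C_1\lambda^n\sum_{|j|\le n}\lambda^{-|j|}\partial_w(x_j).
\end{equation}
We put
$$\Delta_{\p,n}(x)=\sum_{|j|\le n}\lambda^{-|j|}\,\partial_\p(x_j).$$

Choose line bundles $B_i$ on $\mathcal X$ that generate $\NS(X)$, and an integer $b$ such that all the bundles $\mathcal L^b\otimes B_i^{\pm1}$ are relatively ample. Numerical triviality passes from the generic fibre to every fibre. Writing $\mathcal L_n\otimes\mathcal L_{-n}$ in terms of the $B_i$, we thus find positive integers $a_n=O(\lambda^n)$ such that
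\begin{equation}\label{eq:ample}
\mathcal L^{a_n}\otimes\mathcal L_n^{-1}\otimes\mathcal L_{-n}^{-1}\quad\text{is relatively ample on }\mathcal X.
\end{equation}

\subsection{The auxiliary polynomial}
Let $\p\notin S$ be split, and let $q\in\{1,p\}$. The common zero set of the forms $G_{ij}$ in $\mathcal X_\p\times\mathcal X_\p$ is a geometrically irreducible surface $\Gamma_q$. It is the diagonal if $q=1$, and the graph of Frobenius if $q=p$. We say that a subvariety $Z\subseteq X\times X$, defined over a finite extension $K'/K$, \emph{lifts} $\Gamma_q$ if $\Gamma_q$ is an irreducible component of the reduction of $Z$ at some prime of $K'$ above $\p$. This forces $\dim Z=2$.

\begin{lemma}\label{lem:aux}
There is $\eta>0$, depending only on $X,f,K$ and $\delta$, with the following property. Let $\p\notin S$ be split, let $q\in\{1,p\}$, and let $n$ be large enough in terms of $p$, $T$ and these data. Let $Z\subseteq X\times X$ be an irreducible subvariety over $\Kb$ that dominates both factors and does not lift $\Gamma_q$. Then there is a proper closed subset $Z'\subset Z$ such that
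$$\Delta_{\p,n}(x)\ \ge\ \eta\,\frac{\log p}{p}$$
for every pair $(x,x')\in Z\setminus Z'$ of type $q$ with $x\in S_n(T,\delta)$.
\end{lemma}

It matters that neither $\eta$ nor $n$ depends on $Z$, and that $\eta$ does not depend on $p$.

\begin{proof}
Let $e=\dim Z\in\{2,3,4\}$. Choose a finite extension $K'/K$ over which $Z$ is defined, and whose residue fields above $\p$ have more than $\deg Z$ elements. Let $R$ be the localization of $\O_{K'}$ at $\p$, and let $\mathcal Z$ be the normalization of the closure of $Z$ in $(\mathcal X\times\mathcal X)_R$. On $\mathcal Z$ consider the line bundles
$$\mathcal H=\mathcal L\boxtimes\mathcal L,\qquad\mathcal G=\mathcal L^q\boxtimes\mathcal L,\qquad\mathcal M=(\mathcal L_n\otimes\mathcal L_{-n})\boxtimes(\mathcal L_n\otimes\mathcal L_{-n}).$$

Each reduction of $Z$ above $\p$ has at most $\deg Z$ components. They have dimension $e\ge2$, so by assumption none of them lies in $\Gamma_q$. By the size of the residue fields and the Chinese remainder theorem, some $R$-linear combination $G\in H^0(\mathcal Z,\mathcal G)$ of the $G_{ij}$ vanishes on none of these components. Since $\mathcal Z$ is normal, the scheme $\{p=0\}$ has no embedded points, and so $(p,G)$ is a regular sequence. It defines a projective scheme $D$ over $\F_p$, of dimension $e-1$, with
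$$\mathcal H^{e-1}\cdot D\le[K':K]\,q\deg Z.$$

Let $\kappa$ be a large integer, and let $t$ be a positive integer proportional to $\kappa$, to be chosen below. Error terms refer to $\kappa\to\infty$ with all other data fixed. Put $s=\lceil ct\rceil$, and let $J$ be the ideal sheaf generated by $p^s$ and $G^t$.

\emph{Counting conditions.} The sheaf $\O_{\mathcal Z}/J$ has a filtration with $st$ graded pieces, each of the form $\mathcal G^{-j}|_D$ with $0\le j<t$. By \eqref{eq:ample}, for $\kappa$ large the bundle $\mathcal H^{a_n\kappa}\otimes\mathcal M^{-\kappa}\otimes\mathcal G^j$ is globally generated for all $j\ge0$. After extending $\F_p$, it has a section that vanishes at no associated point of $D$. Therefore
$$h^0(D,\mathcal M^\kappa\otimes\mathcal G^{-j})\le h^0(D,\mathcal H^{a_n\kappa}).$$
It follows that $H^0(\mathcal Z,\mathcal M^\kappa\otimes\O_{\mathcal Z}/J)$ has at most $p^\ell$ elements, where
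$$\ell\le(1+o(1))\,ct^2\,\frac{(a_n\kappa)^{e-1}}{(e-1)!}\,[K':K]\,q\deg Z.$$

\emph{Counting unknowns.} A form on $(\P^r)^4$ of degree $\kappa$ in each factor gives a section of $\mathcal M^\kappa$, by substituting the sections $X_i^{(\pm n)}$ of the two copies of $\mathcal X$. By Lemma \ref{lem:expansion}(3), we can choose $\rho$ such monomials that are linearly independent on $Z$, with
$$\rho=(1+o(1))\,\frac{\kappa^e\deg Z_n}{e!}\ \ge\ (1+o(1))\,\frac{(c_0\lambda^n\kappa)^e}{e!}\deg Z.$$
Their $\O_{K'}$-linear combinations form a free abelian group of rank $\rho[K':\Q]$. By the pigeonhole principle, some nonzero combination $\Phi$ is a section of $J\mathcal M^\kappa$ and has all the conjugates of its coefficients bounded by $\exp(U)$, where
$$U\le\frac{\ell\log p}{\rho\,[K':\Q]}+O(1)\le\frac{C_2\,cq\,t^2\log p}{d\,\lambda^n\kappa}+O(1).$$
Here $C_2$ depends only on $c_0$ and $\sup_n a_n\lambda^{-n}$, since $\deg Z$ and $[K':K]$ cancel. Let $Z'$ be the zero set of $\Phi$ in $Z$.

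\emph{The product formula.} Let $(x,x')\in Z\setminus Z'$ be as in the statement. Write $|\Phi|_w$ for the absolute value of $\Phi(x_n,x_{-n},x'_n,x'_{-n})$, computed with coordinates of maximum norm $1$ at $w$ in each factor. This value is nonzero, so
$$\sum_wn_w\log|\Phi|_w=-\kappa\big(h(x_n)+h(x_{-n})+h(x'_n)+h(x'_{-n})\big)\ge-4\kappa T.$$
At archimedean places $|\Phi|_w\le\rho\exp(U)$, and at finite places $|\Phi|_w\le1$.

Consider a place $w$ where \eqref{eq:close} holds. The point $(x,x')$ extends to a $w$-integral point of $\mathcal Z$, at which both $p^s$ and $G^t$ have norm at most $p^{-ct}$. Hence so does the section $\Phi$, in the model norm. By \eqref{eq:loss},
$$\log|\Phi|_w\le-ct\log p+C_1\kappa\lambda^n\sum_{|j|\le n}\lambda^{-|j|}\big(\partial_w(x_j)+\partial_w(x'_j)\big).$$
These places have weight at least $1/(\delta d)$, and $\partial_\p(x'_j)=\partial_\p(x_j)$. Summing over all places gives
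$$2C_1\kappa\lambda^n\Delta_{\p,n}(x)\ \ge\ \frac{ct\log p}{\delta d}-\frac{C_2\,cq\,t^2\log p}{d\,\lambda^n\kappa}-4\kappa T-O(\log\kappa).$$
Take $t=\lfloor\lambda^n\kappa/(2C_2\delta q)\rfloor$, and recall that $c/q=1/(\delta p)$. We get
$$2C_1\Delta_{\p,n}(x)\ \ge\ \frac{1}{4C_2\delta^3d}\cdot\frac{\log p}{p}-\frac{4T}{\lambda^n}-o(1),$$
where the error term does not depend on $x$. The lemma follows with $\eta=1/(16C_1C_2\delta^3d)$, by taking first $n$ and then $\kappa$ large.
\end{proof}

\subsection{Choosing the prime}
The last ingredient is an averaging argument on a Noetherian space, in the spirit of \cite{Gignac}.

\begin{proposition}\label{prop:corr}
Let $S_0\supseteq S_1\supseteq\cdots$ be Zariski dense sets with $S_N\subseteq S_N(T,\delta)$ and $f^{\pm1}(S_{N+1})\subseteq S_N$. For infinitely many split primes $\p\notin S$, there are $q\in\{1,p\}$ and an irreducible surface $Z\subseteq X\times X$ such that:
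\begin{enumerate}
\item $Z$ dominates both factors and is periodic under $f\times f$;
\item $Z$ lifts $\Gamma_q$;
\item the pairs $(x,x')\in Z$ of type $q$ with $x\in S_0$ are Zariski dense in $Z$.
\end{enumerate}
If $I$ is empty, this holds for every split prime $\p\notin S$.
\end{proposition}

\begin{proof}
Choose points $x^{(i)}\in S_i$ such that every proper closed subset of $X$ contains only finitely many of them. Fix a nonprincipal ultrafilter on the indices $i$, and a shift-invariant mean $\mathrm{LIM}$ on bounded sequences. For a bounded function $u$ on $S_0$, put
$$\int u\,d\nu=\mathop{\mathrm{LIM}}_{m\ge0}\ \lim_i\ u\big(f^m(x^{(i)})\big).$$
Then $\nu$ is an $f$-invariant, finitely additive probability measure on all subsets of $S_0$. Each $S_N$ has measure $1$, and each proper closed subset of $X$ has measure $0$.

Put $r_\p=\int\partial_\p\,d\nu$. By \eqref{eq:sumprox}, the series $\sum_\p r_\p$ converges. By invariance,
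$$\int\Delta_{\p,n}\,d\nu\le\frac{\lambda+1}{\lambda-1}\,r_\p\qquad\text{for every }n.$$
The sum of $(\log p)/p$ over the split primes diverges. So the right-hand side is less than $\eta(\log p)/p$ for infinitely many split $\p\notin S$, and for all of them if $I$ is empty. Fix such a prime, and fix $n$ as in Lemma \ref{lem:aux}. For some $q\in\{1,p\}$, the set
$$V=\Big\{x\in S_n:\ (x,x')\text{ has type }q\text{ and }\Delta_{\p,n}(x)<\eta\,\frac{\log p}{p}\Big\}$$
has positive measure.

Let $Z$ be minimal among the closed subsets of $X\times X$ for which $\{x\in V:(x,x')\in Z\}$ has positive measure. Then $Z$ is irreducible, and its proper closed subsets carry measure $0$. This gives (3). The variety $Z$ dominates the first factor, because proper closed subsets of $X$ have measure $0$. It dominates the second factor for the same reason, because $x'$ is a Galois conjugate of $x$. By Lemma \ref{lem:aux} and the definition of $V$, it lifts $\Gamma_q$. In particular $Z$ is a surface.

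For an irreducible surface $Y\subseteq X\times X$ dominating both factors, put
$$\mu(Y)=\inf_{Y^\circ}\ \nu\{x:(x,x')\in Y^\circ\},$$
where $Y^\circ$ runs over the nonempty open subsets of $Y$. We have $\mu(Z)>0$. By \eqref{eq:equivariance} and the invariance of $\nu$, the value $\mu(Y)$ does not change when $Y$ is replaced by its strict transform under $f\times f$. Finitely many distinct surfaces have pairwise disjoint nonempty open subsets, so their values of $\mu$ add up to at most $1$. Hence the orbit of $Z$ is finite.
\end{proof}

\section{Infinitely many covers imply a group structure}\label{sec:covers}

In this section we work over $k=\Kb$. Results quoted over $\mathbb C$ apply over $k$ by the Lefschetz principle. For a birational map $g$ of a surface $Y$, let $C(g)$ be the group of birational self-maps of $Y$ that commute with some positive iterate of $g$. We need two theorems on the plane Cremona group.
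\begin{itemize}
\item[(F4)] There is an integer $J$ such that every finite subgroup of the Cremona group has a normal abelian subgroup of index at most $J$ \cite[Theorem 5.3]{Serre}.
\item[(F5)] Suppose that a subgroup of the Cremona group contains a loxodromic element, and has an infinite normal subgroup that fixes a point of the Picard--Manin hyperbolic space. Then it is conjugate to a group of automorphisms of the variety $\G_m^2$ (Cantat, \cite[Theorem 7.1]{DP}).
\end{itemize}
Finite groups of birational maps of K3 or Enriques surfaces have bounded order. Indeed they act regularly on the minimal model, they lift to the K3 cover, and the automorphism group of a K3 surface acts faithfully on $H^2\cong\Z^{22}$.

\begin{theorem}\label{thm:covers}
Every loxodromic map $f$ has a cover $g$ of one of the following two kinds.
\begin{enumerate}
\item[(a)] The map $g$ is birationally conjugate to a group automorphism of $\G_m^2$ or of an abelian surface.
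\item[(b)] Every cover of $g$ has degree $1$, and $C(g)$ is finitely generated and has only finitely many elements of finite order.
\end{enumerate}
\end{theorem}

\begin{proof}
We assume that $f$ has no cover of kind (a). By Lemma \ref{lem:groups}, no cover is then birationally conjugate to an automorphism of the variety $\G_m^2$, and no cover lives on a surface birational to an abelian surface.

Put $F=k(X)$, let $\phi=f^*$, and extend $\phi$ to an automorphism of $\overline F$. Let $\Omega$ be the union of the finite Galois extensions of $F$ that are stable under $\phi$, and put $\Pi=\gal(\Omega/F)$.

The finite subextensions of $\Omega/F$ are exactly the function fields of the covers of $f$. Indeed, each of them is preserved by a power of $\phi$. Conversely, suppose that $\phi^m|_F$ extends to an automorphism of a finite extension $F'$. An extension of this automorphism to $\overline F$ differs from $\phi^m$ by an element of $\gal(\overline F/F)$. So $\phi^m$ preserves the Galois closure of $F'$, and the compositum of the translates of this closure by $\phi$ is finite and $\phi$-stable. In particular $\Omega$ does not change when $f$ is replaced by a cover.

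\emph{Step 1: $\Pi$ is virtually abelian.} By (F2), each finite quotient of $\Pi$ acts faithfully and birationally on a rational, K3 or Enriques surface. By (F4) and the remark following it, each has a normal abelian subgroup of bounded index. These subgroups form an inverse system of nonempty finite sets, so $\Pi$ has an open abelian subgroup. Replacing $f$ by a cover, we may assume that $\Pi$ is abelian.

\emph{Step 2: $\Pi$ is finite.} Suppose that it is infinite. If $X$ were not rational, all covers would be K3 or Enriques surfaces, and they would have bounded degree. So we may take $X=\P^2$.

The divisorial valuations that ramify in a $\phi$-stable finite extension form an $f$-invariant set, and only finitely many of them are curves of $\P^2$. So each such curve has an orbit of bounded degree. By Lemma \ref{lem:curves}, only finitely many curves of $\P^2$ ramify in $\Omega$.

The group $M=F^\times/k^\times$ is free abelian on the irreducible polynomials in two variables. Let $\Lambda\subseteq M$ be the direct summand generated by the equations of the ramified affine curves. It has finite rank. By Kummer theory, the character group of $\Pi$ is an infinite $\phi$-stable subgroup of $M\otimes\Q/\Z$ contained in $\Lambda\otimes\Q/\Z$. For every $n$ it thus lies in the kernel of
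$$\Lambda\otimes\Q/\Z\longrightarrow\bigoplus_{|j|\le n}(M/\phi^j\Lambda)\otimes\Q/\Z.$$
This kernel is finite if $\Lambda_n=\bigcap_{|j|\le n}\phi^j\Lambda$ is zero. So the $\Lambda_n$ form a decreasing sequence of nonzero saturated subgroups of $\Lambda$. They stabilize to a nonzero $\phi$-stable group.

Lift a basis of this group to functions $u_1,\dots,u_l$. They define a rational map $u\colon X\dashrightarrow\G_m^l$ with $u\circ f=\psi\circ u$, where $\psi$ is an automorphism of the variety $\G_m^l$. Let $W$ be the closure of the image of $u$. The quotient of $W$ by its stabilizer in $\G_m^l$ is of logarithmic general type \cite{Iit76}, so its automorphism group is finite \cite[Theorem 11.12]{Iit82}. No iterate of $f$ fixes a nonconstant function, by Lemma \ref{lem:curves}. Hence this quotient is a point, and $W$ is a translate of a subtorus. The $u_i$ are multiplicatively independent modulo constants, so $W=\G_m^l$. Thus $l\le2$, and Lemma \ref{lem:curves} excludes $l=1$.

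Now $\psi$ is loxodromic, and $f$ acts as an automorphism of the normalization of $\G_m^2$ in $F$. The branch curve of this normalization is $\psi$-invariant, so it is empty by Lemma \ref{lem:groups}. By purity the normalization is \'etale over $\G_m^2$, and is therefore isomorphic to $\G_m^2$. This contradicts our assumption.

\emph{Step 3: the symmetries.} By Step 2 there is a cover $g$, on a surface $Y$, whose function field is $\Omega$. All covers of $g$ have degree $1$.

The group $C(g)$ preserves the axis of $g$ in the Picard--Manin hyperbolic space, together with its orientation; see \cite{Can11}. The signed translation length is a homomorphism $C(g)\to\R$, with absolute value $\log\lambda(\cdot)$. Its image is cyclic by (F3). Its kernel $C_0$ fixes the axis pointwise and contains all the elements of finite order. It remains to see that $C_0$ is finite.

If $Y$ is rational, this follows from (F5) and our assumption. Otherwise we take $Y$ to be a minimal K3 or Enriques surface. Then $C_0$ consists of automorphisms that fix a class of positive square in $\NS(Y)\otimes\R$. By the Hodge index theorem it has finite image in the isometry group of $\NS(Y)$. The automorphisms that act trivially on $\NS(Y)$ preserve a polarization, so they too form a finite group.
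\end{proof}

\section{Proof of Theorem \ref{thm:main}(1)}\label{sec:proof}

The main point is the following claim.

\begin{center}
$(\ast)$ \emph{A loxodromic map with dense abelian orbits is special.}
\end{center}

If a cover of $f$ is special, then so is $f$. By Lemma \ref{lem:lift} and Theorem \ref{thm:covers}, we may therefore assume that $f$ itself is of kind (a) or (b). If $f$ is an automorphism of $\G_m^2$, there is nothing to prove. We show that kind (b) cannot occur, and that an abelian surface must have complex multiplication.

\subsection{Maps of kind (b)}
Pass to a stable model. Enlarge $K$ as in Section \ref{sec:corr}, and so that all the elements of the finitely generated group $C(f)$ are defined over $K$. The graph of a birational map other than the identity lifts the diagonal at only finitely many primes. So we can apply Proposition \ref{prop:corr} to the sets $S_N(T,\delta)$, at a prime $\p$ at which no nontrivial element of finite order of $C(f)$ lifts the diagonal.

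Let $q$ and $Z$ be given by the proposition. Each projection makes a resolution of $Z$ into a cover of $f$, so both projections are birational. Hence $Z$ is the graph of some $g\in C(f)$.

The reduction of $Z$ is an effective cycle of degree $1$ over the second factor, whereas $\Gamma_p$ has degree $p^2$ over it. So $q=1$. By Proposition \ref{prop:corr}(3), we have $g(x)=\tau x$ for a Zariski dense set of points $x$, where $\tau$ depends on $x$. By Lemma \ref{lem:cong}(2) we have $\tau x\ne x$, so $g$ is not the identity. Put $m=p(p-1)\delta!$. Since $g$ is defined over $K$, we have $g^m(x)=\tau^mx=x$ on the same dense set. Thus $g$ has finite order and its graph lifts the diagonal, against the choice of $\p$.

\subsection{Abelian surfaces}
Let $f$ be a group automorphism of an abelian surface $A$. Enlarge $K$ and $S$ so that all endomorphisms are defined over $K$, and so that $\mathcal X$ is an abelian scheme. Here $I$ is empty, so Proposition \ref{prop:corr} applies to every split prime outside $S$. Call such a prime \emph{liftable} if the Frobenius endomorphism of the reduction comes from $\End(A)\otimes\Q$.

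Let $q$ and $Z$ be given by Proposition \ref{prop:corr} at $\p$. The normalization of the first factor in the function field of $Z$ is unramified, because $A$ has no periodic curve. It is therefore an abelian surface. So $Z$ is a translate of an abelian subsurface of $A\times A$ that is isogenous to both factors. Hence $Z$ satisfies an equation
$$a\,y=b(x)+t,\qquad a\in\Z_{\ge1},\quad b\in\End(A),\quad t\in A(\Kb).$$
Since $Z$ lifts $\Gamma_q$, one of the following holds.
\begin{itemize}
\item If $q=p$, then $b/a$ reduces to Frobenius, so $\p$ is liftable.
\item If $q=1$, then $b=a$, because reduction is injective on $\End(A)$. So $y-x$ takes finitely many values on $Z$, and is a constant $u$. As $Z$ is periodic, $u$ is a periodic point, hence torsion. It reduces to $0$, so its order is a power of $p$. Finally, $u=x'-x$ for some pair of type $1$. So $u\ne0$ and $[\Kab(u):\Kab]\le\delta^2$. A multiple of $u$ then has order exactly $p$, and degree at most $\delta^2$ over $\Kab$.
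\end{itemize}

Suppose that infinitely many split primes are not liftable, and fix one of them, $\p_0$, above $p_0$. Let $\mathcal T$ be the set of points of prime order different from $p_0$ that have degree at most $\delta^2$ over $\Kab$. By the above, $\mathcal T$ is infinite. It is $f$-invariant, hence Zariski dense by Lemma \ref{lem:groups}, and it has bounded height. Apply Proposition \ref{prop:corr} at $\p_0$ with $S_N=\mathcal T$ for all $N$, and with $\delta^2$ in place of $\delta$. The points of $\mathcal T$ are unramified at $\p_0$, so $q=p_0$. Hence $\p_0$ is liftable, a contradiction.

So almost every split prime is liftable. Split primes have density $1$. By Chebotarev's theorem, the image of $\gal(\Kb/K)$ on the rational Tate module $V_\ell(A)$ lies in $\End(A)\otimes\Q_\ell$. It commutes with this algebra, so it is commutative. By Faltings' theorem \cite{Faltings}, $V_\ell(A)$ is semisimple and $\End(A)\otimes\Q_\ell$ is the commutant of the image. The commutant of a commutative semisimple algebra acting on a space of dimension $4$ contains a commutative semisimple subalgebra of dimension $4$. The maximal dimension of such a subalgebra is the same for $\End(A)\otimes\Q$ and for $\End(A)\otimes\Q_\ell$. So $A$ has complex multiplication, and $(\ast)$ is proved.

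\subsection{From non-density to finiteness}
Suppose that $f$ is not special, and write $S_N=S_N(T,\delta)$. The Zariski closures of the $S_N$ decrease. So for large $N$ they all equal one closed set $Y$, and $Y\ne X$ by $(\ast)$.

A curve $C\subseteq Y$ contains infinitely many points of $S_{N+1}$. The map $f$ is a local isomorphism at these points and sends them into $S_N$. So $f(C)$ is again a curve in $Y$. Thus $f$ permutes the curves in $Y$, and they are periodic.

For large $N$, the points of $S_N$ outside the periodic curves therefore form a finite set independent of $N$. The map $f$ permutes this set, so it consists of periodic points. This proves the first assertion of Theorem \ref{thm:main}(1).

For the second assertion, let $T$ be the bound of Lemma \ref{lem:bounded}. Apart from the finitely many cycles that meet $I$, every periodic point outside the periodic curves with degree at most $\delta$ over $\Kab$ lies in all the sets $S_N(T,\delta)$. \qed

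\section{Special maps and canonical heights}\label{sec:special}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\pi\circ\varphi=f^m\circ\pi$ as in the definition. Let $K'$ be a finite extension of $K$ over which $A$, its endomorphisms and $\pi$ are defined. Then all the torsion points of $A$ are defined over $K'^{\,\mathrm{ab}}$.

Choose a proper closed subset $B\subset A$ such that, for $z\notin B$, the point $\pi(z)$ is defined and its first $m$ iterates are defined and avoid $I$. If the $\varphi$-orbit of a torsion point $z$ avoids $B$, then $\pi(z)$ is periodic. By Lemma \ref{lem:groups}, it suffices to find infinitely many such $z$.

For infinitely many primes $\ell$, the characteristic polynomial of $\varphi$ has a root modulo $\ell$. Then $\varphi$ has an eigenvector in $A[\ell]$, and its orbit consists of eigenvectors of order $\ell$. Suppose that these orbits meet $B$ for infinitely many $\ell$. By the Manin--Mumford theorem \cite{Laurent,Raynaud}, infinitely many of the points in question lie on a single torsion translate of a one-dimensional connected subgroup $E$. Those of large order lie on $E$ itself. Being eigenvectors, they also lie on $\varphi(E)$. Hence $\varphi(E)=E$, which contradicts Lemma \ref{lem:groups}.
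\end{proof}

\begin{remark}\label{rem:unit}
If $f$ is special, then $\lambda^m$ is an eigenvalue, up to sign, of a matrix in $\mathrm{GL}_2(\Z)$ or $\mathrm{GL}_6(\Z)$. This matrix is the action of $\varphi$ on the characters of the torus, or on $H^2$ of the abelian surface. So $\lambda$ is an algebraic unit, and some power of it has degree at most $6$. Theorem \ref{thm:main}(1) therefore applies whenever $\lambda$ is an integer, or a Salem number of degree at least $8$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:heights}]
A loxodromic polynomial automorphism of $\mathbb A^2$ is conjugate to a composition of H\'enon maps \cite{FM}. So $\lambda$ is an integer, and $f$ is not special by Remark \ref{rem:unit}. It has no periodic curve in $\mathbb A^2$ \cite{BedS}, and affine orbits never meet $I$.

In both cases the following holds on the points under consideration, by \cite{Kaw06,Kaw08}. We have $\hat h=\hat h^++\hat h^-$, where the functions $\hat h^\pm$ are nonnegative and satisfy $\hat h^\pm\circ f=\lambda^{\pm1}\hat h^\pm$. Moreover $h\le C'(\hat h+1)$ for some constant $C'$. Let $N$ be given by Theorem \ref{thm:main}(1) for $T=2C'$, and put $\varepsilon=\lambda^{-N}$. If $\hat h(x)<\varepsilon$, then $\hat h(f^j(x))\le1$ for $|j|\le N$. If moreover $[\Kab(x):\Kab]\le\delta$, then $x\in S_N(T,\delta)$, and the theorem applies.
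\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory 80 (2000).

\bibitem{AZ} F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 29 (2000).

\bibitem{AP} J.~Andrews and C.~Petsche, \emph{Abelian extensions in dynamical Galois theory}, Algebra Number Theory 14 (2020).

\bibitem{BS} M.~Baker and J.~Silverman, \emph{A lower bound for the canonical height on abelian varieties over abelian extensions}, Math. Res. Lett. 11 (2004).

\bibitem{BedS} E.~Bedford and J.~Smillie, \emph{Polynomial diffeomorphisms of $\mathbb C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991).

\bibitem{BC} J.~Blanc and S.~Cantat, \emph{Dynamical degrees of birational transformations of projective surfaces}, J. Amer. Math. Soc. 29 (2016).

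\bibitem{BZ} E.~Bombieri and U.~Zannier, \emph{A note on heights in certain infinite extensions of $\Q$}, Rend. Mat. Acc. Lincei 12 (2001).

\bibitem{Can99} S.~Cantat, \emph{Dynamique des automorphismes des surfaces projectives complexes}, C. R. Acad. Sci. Paris 328 (1999).

\bibitem{Can11} S.~Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).

\bibitem{DP} T.~Delzant and P.~Py, \emph{K\"ahler groups, real hyperbolic spaces and the Cremona group}, with an appendix by S.~Cantat, Compos. Math. 148 (2012).

\bibitem{DF} J.~Diller and C.~Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. 123 (2001).

\bibitem{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007).

\bibitem{Faltings} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

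\bibitem{FP} A.~Ferraguti and C.~Pagano, \emph{$K^{\mathrm{ab}}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.

\bibitem{FM} S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem{Gignac} W.~Gignac, \emph{Measures and dynamics on Noetherian spaces}, J. Geom. Anal. 24 (2014).

\bibitem{Iit76} S.~Iitaka, \emph{Logarithmic forms of algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976).

\bibitem{Iit82} S.~Iitaka, \emph{Algebraic Geometry}, Graduate Texts in Mathematics 76, Springer, 1982.

\bibitem{JSX} Z.~Ji, J.~Song and J.~Xie, \emph{Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.

\bibitem{JXZ} Z.~Ji, J.~Xie and G.-R.~Zhang, \emph{Cyclotomic integral points for affine dynamics}, preprint, 2025.

\bibitem{Kaw06} S.~Kawaguchi, \emph{Canonical height functions for affine plane automorphisms}, Math. Ann. 335 (2006).

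\bibitem{Kaw08} S.~Kawaguchi, \emph{Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint}, Amer. J. Math. 130 (2008).

\bibitem{Laurent} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{MW} Y.~Matsuzawa and L.~Wang, \emph{Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{Raynaud} M.~Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983).

\bibitem{Serre} J.-P.~Serre, \emph{A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank 2 over an arbitrary field}, Mosc. Math. J. 9 (2009).

\bibitem{Xie} J.~Xie, \emph{Periodic points of birational transformations on projective surfaces}, Duke Math. J. 164 (2015).

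\bibitem{Zarhin} Yu.~G.~Zarhin, \emph{Endomorphisms and torsion of abelian varieties}, Duke Math. J. 54 (1987).

\end{thebibliography}
\end{document}
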